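\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\av}[1]{\|#1\|_{\rm av}}
\newcommand{\unl}{u^{\rm nl}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}

\begin{document}

\begin{center}
{\Large Mechanical dispersion in randomly perforated domains:\\[3pt] a proof of the Koch--Brady law}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
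\begin{minipage}{15cm}\small
{\bf Abstract:} We study a tracer carried by Stokes flow through a Poisson bed of fixed balls, with spacing $\eps$ and radii of order $\eps^\alpha$, $\alpha\in(1,3)$. In this regime the mean flow obeys Darcy's law. We prove that, in a typical bed, the displacement of the tracer about the mean motion is asymptotically Gaussian. For balls of radius $a$ and mean velocity $U$, the longitudinal dispersion coefficient exceeds the molecular diffusivity by $\frac34a|U|$, as predicted by Koch and Brady in 1985. For $\alpha>3/2$ the result holds even without molecular diffusion. For $\alpha\le3/2$ it holds for P\'eclet numbers up to $\phi^{-1/4+\delta}$, where $\phi$ is the volume fraction. For $\alpha\le 9/8$ we also obtain the same law for the mean infinite-time dispersion tensor.
\end{minipage}
\end{center}

\bigskip

Slow flow through a porous medium is described by two classical laws. Darcy's law determines the mean velocity $U$. The law of \emph{mechanical dispersion} states that a solute spreads diffusively about the mean motion, with a coefficient that is proportional to $|U|$ and independent of the molecular diffusivity $D_m$ \cite{Saf,Bear}. For a random bed of spheres with radius $a$ and small volume fraction $\phi$, Koch and Brady \cite{KB} found by a formal averaging procedure that, to leading order,
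\begin{equation}\label{KB}
D_\parallel=D_m+\tfrac34\,a|U|,\qquad D_\perp=D_m,
\end{equation}
when the P\'eclet number $a|U|/D_m$ is much larger than $\phi^{1/2}$. The mechanical term does not vanish with $\phi$, and it dominates at large P\'eclet number. The aim of this paper is to derive \eqref{KB} from the Stokes equations.

We use the scaling in which Giunti \cite{Giu} derived Darcy's law. Let $\alpha\in(1,3)$ and let $\Phi^\eps$ be a Poisson process of intensity $\lambda\eps^{-3}$ on $\T^3=\R^3/\Z^3$. Its points carry i.i.d.\ marks $\rho_z$ with values in a bounded interval $[1,\rho_+]$. The solid is
\[
H^\eps:=\bigcup_{z\in\Phi^\eps}B_{\eps^\alpha\rho_z}(z).
\]
We call these balls \emph{grains}. They may overlap, and their nominal volume fraction is $\phi:=\frac43\pi\lambda\E[\rho^3]\eps^{3(\alpha-1)}$. Given a unit vector $e$, let $u_\eps$ solve
\begin{equation}\label{stokes}
-\Delta u_\eps+\nabla p_\eps=6\pi\lambda\E[\rho]\,\eps^{\alpha-3}e,\quad \nabla\cdot u_\eps=0\quad\text{in }\T^3\setminus \overline{H^\eps},\qquad u_\eps=0\quad\text{in }H^\eps .
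\end{equation}
The force is normalized so that the Darcy velocity is $e$. We set $U_\eps:=\int_{\T^3}u_\eps$. The tracer starts from a uniformly distributed point and solves
\begin{equation}\label{sde}
dX_t=u_\eps(X_t)\,dt+\sqrt{2\kappa\eps^\alpha}\,dW_t .
\end{equation}
Here $W$ is a Brownian motion and $\kappa=\kappa_\eps\ge0$ is the inverse P\'eclet number. We write $\P,\E$ for the randomness of the bed, and $\mathbf P,\mathbf E$ for that of $(X_0,W)$. Increments of $X$ are taken in $\R^3$.

Darcy's law in this scaling is due to Allaire \cite{All} for periodic holes and to Giunti \cite{Giu} for random ones; see \cite{HH} for recent work with inertia. These are laws of large numbers, whereas dispersion is produced by the fluctuations that they discard. Gaussian fluctuations of the velocity are known in the Brinkman regime $\alpha=3$, by Rubinstein \cite{Rub} and H\"ofer and Jansen \cite{HJ}. There the screening length is comparable to the size of the system. For $\alpha<3$ the tracer crosses a diverging number of screening lengths.

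The dispersion tensor of a periodic medium was identified by Brenner \cite{Bre}; see \cite{BGW} for its asymptotics. Periodic media do not exhibit mechanical dispersion \cite{KCBB}. Diffusion limits in random flows with a large mean go back to Kesten and Papanicolaou \cite{KP}; see also \cite{FK}. They concern prescribed velocity fields with mixing or Markov properties. In \eqref{stokes} the velocity is a nonlinear and nonlocal function of the grains, its correlations decay only like $|x|^{-3}$, and it vanishes on the solid. Formula \eqref{KB} has been recovered by a formal renormalization argument \cite{DP}. We know of no earlier proof of it, nor of any rigorous derivation of mechanical dispersion from the Stokes equations in a random medium.

Our main result is the following.

\begin{thm}\label{main}
Assume that $\kappa_\eps\to\kappa_0\in[0,\infty)$ as $\eps\downarrow0$, and set
\[
\mathsf D:=\kappa_0 I+a_L\,e\otimes e,\qquad a_L:=\frac34\,\frac{\E[\rho^2]}{\E[\rho]} .
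\]
\begin{itemize}
\item[(a)] Let $\alpha\in(\frac32,3)$. For every $t\in(0,1)$, the law under $\mathbf P$ of
\[
\eps^{-\alpha/2}\big(X_t-X_0-tU_\eps\big)
\]
converges weakly, in $\P$-probability, to the centred Gaussian law with covariance $2t\mathsf D$. The choice $\kappa_\eps=0$ is allowed.
\item[(b)] The same holds for $\alpha\in(1,\frac32]$, provided that
\begin{equation}\label{pe}
\kappa_\eps\ge\phi^{\frac14-\delta}\qquad\text{for some }\delta>0 .
\end{equation}
\item[(c)] Let $\alpha\in(1,\frac98]$ and assume \eqref{pe}. Then the dispersion tensor of the bed,
$\mathsf D_\eps:=\lim_{t\to\infty}\frac1{2t}\mathbf{Cov}(X_t-X_0)$, satisfies $\eps^{-\alpha}\E[\mathsf D_\eps]\to\mathsf D$.
\end{itemize}
\end{thm}

For $\rho\equiv1$ this is \eqref{KB}. The limit in (a) and (b) is the fundamental solution of the advection--dispersion equation in the frame moving with the fluid. All three statements cover the case $\kappa_0=0$, in which only the mechanical term survives.

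The proof has two parts. We first show that adding one grain changes the flow by a Brinkman-screened Stokeslet, up to a relative error $\phi^{1/4}$ (with logarithmic losses) at all distances. The use of the Brinkman kernel as a reference is classical in the physical literature \cite{Hin,KB}. We then turn this estimate into information on the tracer. In case (a) we compare the trajectory with a straight line, by a doubling argument in time. In cases (b) and (c) the trajectory is too long for this. We use instead a covariance identity on Poisson space, in the manner of the Furutsu--Novikov formula \cite{Nov}. It gives an exact expression for the mean tracer flux through a memory kernel, and we prove that this kernel is almost deterministic. The error is then paired with a gradient that the energy identity controls for all times.

\begin{rem}\label{rem}
We comment on the assumptions.
\begin{itemize}
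\item[(i)] The restriction $t<1$ keeps the tracer from travelling around the torus and meeting the same grains again. In (c) the torus is large enough for such returns to be harmless.
\item[(ii)] In \eqref{sde} the tracer has the same diffusivity in both phases, which is one of the cases considered in \cite{KB}. In (a), the probability of ever touching a grain before time $t$ tends to zero (see the Appendix). Hence (a) also holds for impermeable grains.
\item[(iii)] We do not prove (b) or (c) for impermeable grains or beyond the range \eqref{pe}, which is probably not optimal. We do not treat an infinite bed at fixed $\phi$, nor the corrections of higher order in $\phi$ computed in \cite{KB}.
\end{itemize}
\end{rem}

Section \ref{s.set} fixes the notation and computes the constant $a_L$. Section \ref{s.unif} contains the estimates on the Stokes flow. Sections \ref{s.a}, \ref{s.b} and \ref{s.c} prove the three parts of Theorem \ref{main}. Auxiliary statements are proved in the Appendix.

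\section{Setting and notation}\label{s.set}

We divide lengths and times by $\eps^\alpha$. The grains then have radii $\rho_z$, and their centres have intensity $n$ in $\T:=\R^3/L\Z^3$, where
\[
L:=\eps^{-\alpha},\qquad n:=\lambda\eps^{3(\alpha-1)},\qquad \ell:=(6\pi n\E[\rho])^{-1/2}.
\]
The length $\ell$ is the screening length. We have $n\simeq\phi\simeq\ell^{-2}$ and $L\simeq\ell^{2\alpha/(3\alpha-3)}$. The last exponent is always larger than $1$. It is less than $2$ in case (a), at least $2$ in case (b), and at least $6$ in case (c). Condition \eqref{pe} gives $\kappa\gtrsim\ell^{-1/2+2\delta}$, and we may assume $\delta<\frac14$. We fix $t\in(0,1)$ and set $T:=tL$.

Let $\eta$ be the marked point process and $\nu$ its intensity measure. We write $z$ both for a marked point and for its position. Let $V(\eta)$ be the space of divergence-free fields in $H^1(\T)^3$ that vanish on the grains. The velocity $u\in V(\eta)$ is defined by
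\[
\int\nabla u:\nabla\varphi=\ell^{-2}\int e\cdot\varphi\qquad\text{for all }\varphi\in V(\eta),
\]
and $u:=0$ if $\eta$ is empty. It is a stationary random field, and we set $\bar u:=\E\fint u$. Poincar\'e's inequality gives $\|u\|_{H^1(\T)}\lesssim L^C$ for every configuration.

The tracer solves $dX=u(X)\,d\tau+\sqrt{2\kappa}\,dW$. Since $u\in H^1\subset L^6$, it is well defined by \cite{KR} for $\kappa>0$ and by \cite{DL} for $\kappa=0$. Given $\eta$, it is a stationary process, and its time reversal has drift $-u$. The stochastic calculus identities used below are classical for smooth $u$ and extend by mollification.

\subsection{Notation}
We always take $\eps$ small. Constants in $\lesssim$ and $\simeq$ are independent of $\eps$. We write $a\la b$ for $a\le C(\log\ell)^Cb$, and $\av{f}:=(\E\fint_\T|f|^2)^{1/2}$. For $x\in\T$, $|x|$ is the distance to the origin in $\T$. Note that $|\tau e'|\gtrsim\tau$ for $\tau\le T$ and $e'$ close to $e$. The operator $S_s$ is the convolution with a standard radial mollifier supported in $B_s$, and $S_0$ is the identity. We use the weights
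\[
\omega(x):=(1+|x|/\ell)^{-3},\qquad w(x):=\frac{(1+|x|/\ell)^{-2}}{1+|x|},\qquad w_1(x):=\frac{w(x)}{1+|x|}.
\]
Splitting each convolution according to which argument is larger gives
\begin{equation}\label{conv}
\begin{gathered}
\textstyle\int\omega\la\ell^3,\qquad \int w\la\ell^2,\qquad \omega*\omega\la\ell^3\omega,\qquad w*w_1\la\omega,\\
w*w\lesssim\ell\,\omega\log(2+|x|/\ell),\qquad w_1*w_1\lesssim(1+|x|)^{-1}.
\end{gathered}
\end{equation}

For a function $F$ of $\eta$, set $F^z:=F(\eta+\delta_z)$ and $D_zF:=F^z-F$. Let $\eta_p$ be obtained by keeping each point of $\eta$ with probability $p$ and adding an independent Poisson process of intensity $(1-p)\nu$. The operator $\cR F:=\int_0^1\E[F(\eta_p)\mid\eta]\,dp$ is positive, preserves constants and is a contraction of $L^2(\P)$. If $F,F'$ and their differences are square integrable, then \cite[Theorems 18.7 and 20.2]{LP}
\begin{equation}\label{cov}
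\operatorname{Var}F\le\int\E|D_zF|^2\,\nu(dz),\qquad
\operatorname{Cov}(F,F')=\int\E\big[(\cR D_zF)\,D_zF'\big]\,\nu(dz).
\end{equation}
Our use of the first inequality follows the sensitivity method of quantitative homogenization \cite{GO}.

\subsection{The linear part of the velocity}
Let $G$ be the periodic Brinkman kernel. Its Fourier multiplier is $\Pi_k/(|k|^2+\ell^{-2})$, where $\Pi_k$ is the projection onto $k^\perp$ and $\Pi_0=I$. If $\Gamma$ and $\Gamma_\ell$ are the periodic Green functions of $-\Delta$ and $-\Delta+\ell^{-2}$, then $G=\Gamma_\ell I+\ell^2\nabla^2(\Gamma-\Gamma_\ell)$. From this formula,
\begin{equation}\label{G}
|\nabla^iG(x)|\lesssim_i|x|^{-1-i}(1+|x|/\ell)^{-2},\qquad |G-G_0|+|\nabla(G-G_0)|\lesssim\ell^{-1}\ \text{ in }B_\ell,
\end{equation}
where $G_0(x)=\frac1{8\pi}(\frac I{|x|}+\frac{x\otimes x}{|x|^3})$ is the Oseen tensor. We define
\[
g_z:=-6\pi\rho_z\,(S_1G)(\cdot-z)e,\qquad \xi:=e+\sum_{z\in\eta}g_z,\qquad \unl:=u-\bar u-\xi .
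\]
Both $\xi$ and $\unl$ are centred, because $\int G=\ell^2I$. For $0\le s\le\ell^{1/2}$ we have $|S_sg_0|\lesssim w$ and $|\nabla S_sg_0|\lesssim w_1$. The covariance of $S_s\xi$ and $\xi$ is
\[
C_s(x):=\int S_sg_z(-x)\otimes g_z(0)\,\nu(dz).
\]
The next lemma is the computation of Koch and Brady.

\begin{lem}\label{l.gk}
Let $0\le s\le\ell^{1/2}$, $e'\to e$, and $T'\le T$ with $T'/\ell\to\infty$. Then
\[
\int_0^T|C_s(\tau e')|\,d\tau\lesssim1,\qquad \int_0^{T'}C_s(\tau e')\,d\tau\to a_L\,e\otimes e .
\]
\end{lem}

\subsection{Good configurations}
A centre is \emph{crowded} if another centre lies within distance $\ell^{1/2}$. Given $M$, we call a configuration \emph{good} if, for all $x\in\T$ and $r\in[\ell^{2/3},\ell]$, the following hold.
\begin{itemize}
\item[(G1)] $B_{\ell^{1/2}}(x)$ contains at most $M$ centres.
\item[(G2)] For all $\varphi\in H^2_0(B_r(x))$,
\[
\Big|\sum_{z\in\eta}6\pi\rho_z\varphi(z)-\ell^{-2}\int\varphi\Big|\le M(\log\ell)^2\sqrt{nr^3}\;r^{1/2}\|\nabla^2\varphi\|_{L^2}.
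\]
\item[(G3)] $B_r(x)$ contains at most $Mr\ell^{-1/2}$ crowded centres.
\end{itemize}
By (G2), a ball of any radius $r$ contains $\la1+nr^3$ centres.

\begin{lem}\label{l.good}
For every $A$ there is $M$ such that the event $\cG$ that $\eta$ is good has probability at least $1-\ell^{-A}$. Adding one point to a good configuration gives a good configuration, with a larger constant $M$.
\end{lem}

We fix $A$ large in terms of $\alpha$. Quantities bounded by a fixed power of $L$ then give a negligible contribution on $\cG^c$.

\section{Uniform bounds}\label{s.unif}

Let $d(x)$ be the distance from $x$ to the nearest centre of $\eta$, and set
\[
\beta(x):=\ell^{-1/2}+\frac1{1+d(x)},\qquad b_z:=D_zu-g_z=D_z\unl,\qquad \cE_z:=\sup_x\frac{\|b_z\|_{L^2(B_\ell(x))}}{\omega(x-z)} .
\]
The following lemma contains all that we need about the flow.

\begin{lem}\label{l.flow}
For every good configuration and all $x$ and $z$,
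\begin{equation}\label{quenched}
\|u-e\|_{H^1(B_1(x))}\la\beta(x),\qquad \cE_z\la\ell^{1/2}\beta(z),\qquad \|D_zu\|_{L^2(B_\ell(x))}\la\ell^{1/2}\omega(x-z).
\end{equation}
Moreover,
\begin{equation}\label{annealed}
\E[\cE_z^2]\la1,\qquad \av{u-e}\la\ell^{-1/2},\qquad \av{\unl}\la\ell^{-1},\qquad \E\Big|\fint u-\bar u\Big|^2\la\ell^2L^{-3}.
\end{equation}
\end{lem}

In particular $|\bar u-e|\la\ell^{-1/2}$. The last bound in \eqref{annealed} shows that we may replace $U_\eps$ by $\bar u$ in parts (a) and (b) of the theorem.

We deduce Lemma \ref{l.flow} from a deterministic estimate for general forces. Let $\eta$ be good. In the spirit of \cite{GH}, we first enclose the clusters in separated balls. Start from the grains. Whenever two balls of radii $r,r'$ have intersecting doubles, replace them by a ball of radius $3(r+r')$ concentric with one of them. A ball formed from $m$ grains has radius at most $6^{m-1}\rho_+$, so (G1) forces $m\le M$ throughout. We end with balls $B^j$ of bounded radii which cover the grains and have disjoint doubles $2B^j$. Their centres $y_j$ are points of $\eta$.

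A divergence-free $\varphi\in H^1(B^j)^3$ has a divergence-free extension $E_j\varphi\in H^1_0(2B^j)^3$, with $E_j$ linear and uniformly bounded. To obtain it, extend $\varphi$ and correct the divergence in the annulus by Bogovskii's operator \cite[Section III.3]{Gal}.

Given $\psi\in L^2(\T)^3$, let $v\in V(\eta)$ be such that
\[
\sigma(\varphi):=\int\psi\cdot\varphi-\int\nabla v:\nabla\varphi
\]
vanishes on $V(\eta)$. The force exerted on $B^j$ is the functional $\sigma_j(\varphi):=\sigma(E_j\varphi)$. For divergence-free $\varphi$ we have $\varphi-\sum_jE_j\varphi\in V(\eta)$. Hence
\begin{equation}\label{sigma}
\sigma(\varphi)=\sum_j\sigma_j(\varphi),\qquad\text{and}\quad \sigma_j(\varphi)=0\ \text{ if $\varphi$ vanishes on the grains in }B^j .
\end{equation}
We extend $\sigma_j$ to $H^1(B^j)^3$ without increasing its norm $\|\sigma_j\|$. The total force $F_j\in\R^3$ is its restriction to constant fields.

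\begin{lem}\label{l.det}
Let $\Lambda\equiv1$ or $\Lambda=\omega(\cdot-x_0)$. Assume that $\|\psi\|_{L^2(B_\ell(x))}\lesssim\ell^{-1/2}\Lambda(x)$ for all $x$, and set $\bar v:=G*\psi$. Then
\[
|\bar v(x)|+\ell^{1/2}[\bar v]_{C^{1/2}(B_\ell(x))}\la\Lambda(x),\quad \|v-\bar v(x)\|_{H^1(B_1(x))}\la\beta(x)\Lambda(x),\quad\|\sigma_j\|\la\Lambda(y_j).
\]
If $B^j$ is a single grain with centre $z$, at distance $d_z$ from the other centres, then
\[
|F_j-6\pi\rho_z\bar v(z)|\la(\ell^{-1/2}+d_z^{-1})\Lambda(z).
\]
\end{lem}

\begin{proof}
The weight $\Lambda$ varies by a bounded factor over distances of order $\ell$, and $\omega*\Lambda\la\ell^3\Lambda$. Set
\[
\cN:=1+\sup_x\Lambda(x)^{-1}\|v\|_{H^1(B_1(x))}<\infty .
\]
By definition of $\sigma_j$ we have $\|\sigma_j\|\lesssim\cN\Lambda(y_j)$. We shall show that $\cN\la1$.

Let $(\varphi,\varphi')_\ell:=\int\nabla\varphi:\nabla\varphi'+\ell^{-2}\varphi\cdot\varphi'$. By Sobolev's inequality, the associated norm $\|\cdot\|_\ell$ controls the $H^1$ norm on balls of bounded radius. By \eqref{sigma},
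\[
v=\bar v+G*\mu,\qquad\mu:=\ell^{-2}v-\sum_j\sigma_j .
\]
Put $s:=\ell^{3/4}$. With a smooth cut-off, write $G=G^<+G^>$, where $G^<$ equals $G$ in $B_s$ and vanishes outside $B_{2s}$. Define $v^>:=G^>*\mu$ and $\tilde v:=\bar v+v^>$.

\smallskip\noindent\textit{Step 1. (The near field)} Let $J$ be any set of indices with $|y_j-x|\le3\ell^{1/2}$. We claim that
\begin{equation}\label{near}
\Big\|v-\tilde v+\sum_{j\in J}G*\sigma_j\Big\|_{H^1(B_1(x))}\la\cN\Lambda(x)\Big(\ell^{-1/2}+\max_{k\notin J}\frac1{1+|x-y_k|}\Big).
\end{equation}
On $B_1(x)$ the field on the left equals $\ell^{-2}G^<*v-\sum_{k\notin J}G^<*\sigma_k$. The first term is $\lesssim\ell^{-2}s^2\cN\Lambda=\ell^{-1/2}\cN\Lambda$. Next,
\[
\|G^<*\sigma_k\|_{H^1(B_1(x))}\lesssim\|\sigma_k\|(1+|x-y_k|)^{-1}.
\]
At bounded distance this follows from $\|G*\sigma_k\|_\ell\lesssim\|\sigma_k\|$, and otherwise from \eqref{G}. By (G1), boundedly many $y_k$ lie within $3\ell^{1/2}$ of $x$. The others contribute $\la\cN\Lambda\sum_r(1+nr^3)/r$, summed over dyadic $r$ with $\ell^{1/2}\lesssim r\lesssim s$. This is $\la\ell^{-1/2}\cN\Lambda$, which proves \eqref{near}.

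\smallskip\noindent\textit{Step 2. (Smoothness of the far field)} For $i=0,1,2$,
\begin{equation}\label{smooth}
\|\nabla^i\bar v\|_{L^2(B_\ell(x))}\la\ell^{3/2-i}\Lambda(x),\qquad|\nabla^iv^>(x)|\la\ell^{-i}\cN\Lambda(x).
\end{equation}
For $\bar v$, apply Plancherel's theorem to $\psi\mathbf 1_{B_{2\ell}(x)}$ and \eqref{G} to the rest of $\psi$. For $v^>$, recall that a ball of radius $s$ contains $\la ns^3$ centres. Therefore
\[
|\nabla^iv^>(x)|\la\cN\ell^{-2}\int(s+|y|)^{-1-i}(1+|y|/\ell)^{-2}\Lambda(x-y)\,dy\la\ell^{-i}\cN\Lambda(x).
\]
The embeddings $H^2\subset W^{1,6}\subset C^{1/2}$ on $B_\ell(x)$ now give the bound on $\bar v$ in the lemma. They also give
\begin{equation}\label{osc}
\|\bar v\|_{H^1(B_1(x))}\la\Lambda(x),\qquad|\tilde v(x)|+\ell^{1/2}\|\tilde v-\tilde v(x)\|_{H^1(B_R(x))}\la_R\cN\Lambda(x)
\end{equation}
for every fixed $R$.

\smallskip\noindent\textit{Step 3. (Stokes' law)} Let $B^j$ be a single grain with centre $z$. As $v=0$ in $B^j$, estimate \eqref{near} with $J=\{j\}$ and \eqref{osc} give
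\[
\|G*\sigma_j-\tilde v(z)\|_{H^1(B^j)}\la\cN\Lambda(z)(\ell^{-1/2}+d_z^{-1}).
\]
For $y\in B^j$ we have the classical identity $\fint_{\partial B^j}G_0(x-y)\,dx=(6\pi\rho_z)^{-1}I$. By \eqref{G}, the average of $G*\sigma_j$ over $\partial B^j$ is thus $F_j/(6\pi\rho_z)+O(\|\sigma_j\|/\ell)$. The trace inequality yields
\begin{equation}\label{faxen}
|F_j-6\pi\rho_z\tilde v(z)|\la\cN\Lambda(z)(\ell^{-1/2}+d_z^{-1}).
\end{equation}

\smallskip\noindent\textit{Step 4. (Screening)} Let $r\in[\ell^{2/3},\ell]$ and let $\varphi\in C_c^\infty(B_r(x))$ be scalar, with $|\nabla^i\varphi|\le r^{-i}$ for $i\le2$. We claim that
\begin{equation}\label{screen}
|\langle\mu,\varphi\rangle|\la r\ell^{-1/2}\cN\Lambda(x).
\end{equation}
We decompose $\langle\mu,\varphi\rangle$ as
\[
\ell^{-2}\!\int(v-\tilde v)\varphi+\Big(\ell^{-2}\!\int\tilde v\varphi-\sum_z6\pi\rho_z(\tilde v\varphi)(z)\Big)+\Big(\sum_z6\pi\rho_z(\tilde v\varphi)(z)-\sum_j\langle\sigma_j,\varphi\rangle\Big).
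\]
For the first term we use \eqref{near} with $J=\emptyset$, together with $\int_{B_{2r}(x)}\beta\la r^3\ell^{-1/2}+nr^3\ell$. This gives $\la\ell^{-5/2}r^3\cN\Lambda$.

For the second term, \eqref{smooth} and the embeddings of Step 2 give $r^{1/2}\|\nabla^2(\tilde v\varphi)\|_{L^2}\la\cN\Lambda$. By (G2) this term is $\la r^{3/2}\ell^{-1}\cN\Lambda$.

In the third term, a centre that is not crowded is the centre of a single grain $B^j$. By \eqref{faxen} and $|\nabla\varphi|\le\ell^{-1/2}$ it contributes $\la\ell^{-1/2}\cN\Lambda$, and there are $\la nr^3$ such centres. The remaining balls $B^j$ contain only crowded centres. Each contributes $\la\cN\Lambda$, and by (G3) there are $\lesssim r\ell^{-1/2}$ of them. Since $r\le\ell$, these bounds prove \eqref{screen}.

Now cut each entry of $G^>(x-\cdot)$ with a smooth partition of unity. Use boundedly many pieces at each dyadic distance $r$ from $x$ with $s\lesssim r\lesssim\ell$, and pieces of diameter $\simeq\ell$ further away. By \eqref{G}, the former are test functions as in \eqref{screen} multiplied by $O(1/r)$. The latter, centred at points $x'$, are such test functions multiplied by $O(\omega(x-x')/\ell)$. Summing \eqref{screen} over the pieces gives $|v^>|\la\ell^{-1/2}\cN\Lambda$. With \eqref{smooth} we get
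\begin{equation}\label{small}
|v^>(x)|+\|v^>\|_{H^1(B_1(x))}\la\ell^{-1/2}\cN\Lambda(x).
\end{equation}

\smallskip\noindent\textit{Step 5. (Conclusion)} Fix $x$. By (G1), some subinterval of $[\frac12\ell^{1/2},\ell^{1/2}]$ of length $\gtrsim\ell^{1/2}$ contains none of the numbers $|y_k-x|$. Let $J$ be the set of indices for which $|y_j-x|$ lies below this interval. Set
\[
v_J:=-\sum_{j\in J}G*\sigma_j,\qquad v':=v-v_J .
\]
By \eqref{near}, \eqref{osc} and \eqref{small}, the $H^1$ norm of $v'$ on $B_1(x)$ and on each $B^j$, $j\in J$, is $\la\Lambda(x)(1+\ell^{-1/2}\cN)$.

For $j\in J$ and divergence-free $\varphi$ we have $\sigma_j(\varphi)=-(v_J,E_j\varphi)_\ell$. Hence $\|\sigma_j\|\lesssim\|v_J\|_\ell$. Since $\sigma_j(v)=0$ by \eqref{sigma},
\[
\|v_J\|_\ell^2=-\sum_{j\in J}\sigma_j(v_J)=\sum_{j\in J}\sigma_j(v')\lesssim\|v_J\|_\ell\max_{j\in J}\|v'\|_{H^1(B^j)} .
\]
It follows that $\|v\|_{H^1(B_1(x))}\la\Lambda(x)(1+\ell^{-1/2}\cN)$. Thus $\cN\la1+\ell^{-1/2}\cN$, and so $\cN\la1$. The lemma now follows from \eqref{near} with $J=\emptyset$, \eqref{osc}, \eqref{faxen} and \eqref{small}.
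\end{proof}

\begin{proof}[Proof of Lemma \ref{l.flow}]
The first bound in \eqref{quenched} is Lemma \ref{l.det} with $\psi=\ell^{-2}e$ and $\Lambda\equiv1$, for which $\bar v=e$.

We prove the second by duality. Let $\psi$ be supported in $B_\ell(x_0)$, with $\|\psi\|_{L^2}=\ell^{-1/2}$. Let $v\in V(\eta)$ be the corresponding solution, so that Lemma \ref{l.det} applies with $\Lambda=\omega(\cdot-x_0)$. Let $\sigma^z_j$ and $F^z_j$ be the forces associated with $u^z$ in the good configuration $\eta+\delta_z$. Let $B^j$ be the ball of that configuration which contains the new grain. Since $u^z-u\in V(\eta)$, and $v$ vanishes on all the old grains, \eqref{sigma} gives
\[
\int\psi\cdot D_zu=\int\nabla v:\nabla u^z-\ell^{-2}\int e\cdot v=-\sigma^z_j(v).
\]
By Lemma \ref{l.det},
\[
\|\sigma_j^z\|\la1,\qquad\|v-\bar v(z)\|_{H^1(B^j)}\la\beta(z)\Lambda(z),\qquad|F^z_j-6\pi\rho_ze|\la\beta(z).
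\]
In the last bound, if $B^j$ is not a single grain then $\beta(z)\gtrsim1$ and there is nothing to prove. On the other hand, $\int\psi\cdot g_z=-6\pi\rho_z\,e\cdot S_1\bar v(z)$, and $|S_1\bar v(z)-\bar v(z)|\la\ell^{-1/2}\Lambda(z)$. Hence $|\int\psi\cdot b_z|\la\beta(z)\omega(z-x_0)$, which is the bound on $\cE_z$. The third bound follows, because $\beta\le2$ and $\|g_z\|_{L^2(B_\ell(x))}\lesssim\ell^{1/2}\omega(x-z)$.

Next, $\E[\beta(x)^2]\lesssim\ell^{-1}+n\int_{|y|\le\ell^{1/2}}|y|^{-2}dy\lesssim\ell^{-1}$. This gives the first two bounds in \eqref{annealed}. Since $\|b_z\|_{L^2(\T)}\lesssim\cE_z$, the variance inequality in \eqref{cov} gives $\av{\unl}^2\la n$. Finally, $\|D_zu\|_{L^1(\T)}\la\ell^2$ on $\cG$, so \eqref{cov} gives $\operatorname{Var}\fint u\la nL^3(\ell^2L^{-3})^2$.
\end{proof}

\section{Proof of Theorem \ref{main}, (a)}\label{s.a}

In this section $T\le\ell^{2-c}$ for some $c>0$, and $\|\cdot\|_2$ denotes the norm of $L^2(\P\otimes\mathbf P)$. We define
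\[
Y_\tau:=X_\tau-X_0-\tau\bar u,\qquad I_\tau(x):=\int_0^\tau\xi(x+\tau'\bar u)\,d\tau',\qquad Z_\tau:=Y_\tau-\sqrt{2\kappa}\,W_\tau-I_\tau(X_0).
\]
The next lemma says that the tracer samples the linear field along a straight line.

\begin{lem}\label{l.line}
We have $\E\mathbf E\big[|Z_T|\wedge\sqrt T\big]\la T/\ell$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}, (a)]
Fix $\zeta_0\in\R^3$ and let $\zeta:=L^{-1/2}\zeta_0$. It suffices to prove that
\begin{equation}\label{char}
\mathbf E\big[e^{i\zeta\cdot Y_T}\big]\to e^{-t\,\zeta_0\cdot\mathsf D\zeta_0}\qquad\text{in $\P$-probability.}
\end{equation}
Since $\sqrt T\le\ell^{1-c/2}$, Lemma \ref{l.line} shows that $Z_T/\sqrt T\to0$ in probability. Up to an error that vanishes in $L^1(\P)$, the left side of \eqref{char} is therefore $e^{-\kappa t|\zeta_0|^2}\fint e^{i\zeta\cdot I_T}$.

Let $a_z:=\int_0^Tg_z(\tau\bar u)\,d\tau$, so that $|a_z|\la1$. The formula for the characteristic function of a Poisson sum gives
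\[
\E\fint e^{i\zeta\cdot I_T}=\exp\int\big(e^{i\zeta\cdot a_z}-1-i\zeta\cdot a_z\big)\,\nu(dz).
\]
We have $\sup_z|\zeta\cdot a_z|\to0$. By Lemma \ref{l.gk} and dominated convergence,
\[
\int(\zeta\cdot a_z)^2\,\nu(dz)=2\int_0^T\!\!\int_0^{T'}\zeta\cdot C_0(\tau\bar u)\zeta\,d\tau\,dT'\to2t\,a_L(\zeta_0\cdot e)^2 .
\]
So the mean has the required limit. Finally, $|D_z\fint e^{i\zeta\cdot I_T}|\lesssim|\zeta|\,T\fint w\la|\zeta|\,T\ell^2L^{-3}$. By \eqref{cov} the variance is $\la\ell^2L^{-2}$, which tends to zero.
\end{proof}

\subsection{Proof of Lemma \ref{l.line}}
By Lemma \ref{l.gk} and \eqref{conv}, for $\tau\le T$,
\begin{equation}\label{Ibound}
\av{I_\tau}^2\lesssim\tau,\qquad\av{\nabla I_\tau}^2\lesssim n\tau\int_0^\tau(w_1*w_1)(\tau'\bar u)\,d\tau'\la\tau\ell^{-2},\qquad\av{\nabla\xi}\lesssim\ell^{-1}.
\end{equation}
As in \cite{CDL}, we use the inequality $|f(x)-f(y)|\le C|x-y|\,(\mathsf M|\nabla f|(x)+\mathsf M|\nabla f|(y))$, where $\mathsf M$ is the maximal operator. Given $\eta$, both $X_\tau$ and $X_0+\tau\bar u$ are uniformly distributed. Since $\mathsf M$ is bounded on $L^2$, we obtain
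\[
|I_\tau(X_\tau)-I_\tau(X_0+\tau\bar u)|\le|Y_\tau|\,\cM_\tau
\]
for a random variable $\cM_\tau\ge0$ with $\|\cM_\tau\|_2\la\sqrt\tau/\ell$.

Let $\tau_0=2^{-k}T\in[1,2)$. For $\tau\le\tau_0$ we have $\|Y_\tau\|_2\lesssim1$. The same maximal inequality, applied to $\xi$, and \eqref{annealed} give
\[
\E\mathbf E|Z_{\tau_0}|\lesssim\av{\unl}+\av{\nabla\xi}\la\ell^{-1}.
\]
To double the time, we write
\[
Z_{2\tau}=Z_\tau+Z'_\tau+I_\tau(X_\tau)-I_\tau(X_0+\tau\bar u),\qquad Z'_\tau:=\int_\tau^{2\tau}(u-\bar u)(X_{\tau'})\,d\tau'-I_\tau(X_\tau).
\]
By stationarity $Z'_\tau$ has the law of $Z_\tau$. With $\gamma:=1/\log\ell$, we claim that
\[
|Z_{2\tau}|\wedge\sqrt T\le(1+\gamma)\big(|Z_\tau|\wedge\sqrt T\big)+|Z'_\tau|\wedge\sqrt T+\big(\sqrt{2\kappa}|W_\tau|+|I_\tau(X_0)|\big)\cM_\tau+\sqrt T\,\mathbf 1_{\cM_\tau>\gamma}.
\]
This is trivial if $|Z_\tau|\vee|Z_\tau'|\ge\sqrt T$ or $\cM_\tau>\gamma$. Otherwise it follows from $|Y_\tau|\le|Z_\tau|+\sqrt{2\kappa}|W_\tau|+|I_\tau(X_0)|$.

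By \eqref{Ibound}, the last two terms have expectation $\la\tau/\ell+\sqrt T\,\tau/\ell^2\lesssim\tau/\ell$. Hence $f(\tau):=\tau^{-1}\E\mathbf E[|Z_\tau|\wedge\sqrt T]$ satisfies
\[
f(2\tau)\le(1+\gamma/2)f(\tau)+C(\log\ell)^C\ell^{-1}.
\]
After $k\lesssim\log\ell$ iterations we get $f(T)\la\ell^{-1}$.\qed

\section{Proof of Theorem \ref{main}, (b)}\label{s.b}

We now assume \eqref{pe}. We smooth the two parts of the velocity at different scales, and set
\[
\tilde u:=S_{\ell^{1/2}}\xi+S_{\ell^{3/4}}\unl,\qquad\tilde g_z:=S_{\ell^{1/2}}g_z,\qquad h_z:=\cR D_z\tilde u=\tilde g_z+S_{\ell^{3/4}}\cR b_z .
\]
Let $\mathbf E^z_y$ be the expectation for the diffusion $X^*$ with drift $-u^z$ and diffusivity $\kappa$, started at $y$. For $\zeta\in\R^3$ we define
\[
h_{z,\tau}(y):=\mathbf E^z_y\big[e^{i\zeta\cdot(y-X^*_\tau-\tau\bar u)}h_z(X^*_\tau)\big],\qquad K_\tau(y):=\int h_{z,\tau}(y)\otimes D_zu(y)\,\nu(dz).
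\]
The random matrix field $K_\tau$ is the memory kernel. We compare it with the deterministic matrix $\bar K_\tau:=C_{\ell^{1/2}}(\tau e)$.

\begin{lem}\label{l.kernel}
The field $u-\bar u-\tilde u$ has zero spatial mean. For $|\zeta|\lesssim\ell^{-1}$,
\[
\av{\nabla\Delta^{-1}(u-\bar u-\tilde u)}+\Big\|\int_0^T|K_\tau-\bar K_\tau|\,d\tau\Big\|_{\rm av}\la\ell^{-1/4}.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}, (b)]
We again prove \eqref{char}. As $L\gtrsim\ell^2$, the vector $\zeta=L^{-1/2}\zeta_0$ satisfies $|\zeta|\lesssim\ell^{-1}$. Let
\[
Q_\tau f(x):=\mathbf E\big[e^{i\zeta\cdot(X_\tau-x-\tau\bar u)}f(X_\tau)\,\big|\,X_0=x\big],\qquad\theta_\tau:=Q_\tau1,\qquad\nabla_\zeta:=\nabla+i\zeta .
\]
The left side of \eqref{char} is $\fint\theta_T$. The generator of $Q_\tau$ is $\kappa\nabla_\zeta\cdot\nabla_\zeta+u\cdot\nabla_\zeta-i\zeta\cdot\bar u$. Since $u$ is divergence-free, the energy identity gives $2\kappa\int_0^\infty\fint|\nabla_\zeta\theta_\tau|^2d\tau\le1$. Hence, for every configuration,
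\begin{equation}\label{energy}
\fint\Theta^2\le\frac T{2\kappa},\qquad\text{where }\ \Theta:=\int_0^T|\nabla_\zeta\theta_\tau|\,d\tau .
\end{equation}
Adding a grain changes the generator by $D_zu\cdot\nabla_\zeta$. Duhamel's formula reads
\begin{equation}\label{duhamel}
D_z\theta_\tau=\int_0^\tau Q^z_{\tau'}\big[D_zu\cdot\nabla_\zeta\theta_{\tau-\tau'}\big]\,d\tau' .
\end{equation}

\smallskip\noindent\textit{Step 1. (A closed equation for the mean)} The function $m(\tau):=\E\fint\theta_\tau$ satisfies $|m|\le1$ and
\[
m'=-\kappa|\zeta|^2m+i\zeta\cdot\E\fint(u-\bar u)\theta_\tau .
\]
By time reversal, $\fint h_z\,Q^z_{\tau'}f=\fint h_{z,\tau'}f$. As $\tilde u$ is centred, the covariance identity in \eqref{cov} and \eqref{duhamel} give the exact formula
\[
\E\fint\tilde u\,\theta_\tau=\int_0^\tau\E\fint K_{\tau'}\nabla_\zeta\theta_{\tau-\tau'}\,d\tau' .
\]
Since $\bar K_{\tau'}$ is a constant matrix and $\E\fint\nabla_\zeta\theta_\tau=i\zeta\,m(\tau)$, we find
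\begin{equation}\label{volterra}
m'(\tau)=-\kappa|\zeta|^2m(\tau)-\int_0^\tau\zeta\cdot\bar K_{\tau'}\zeta\;m(\tau-\tau')\,d\tau'+\varrho(\tau),
\end{equation}
where
\[
\varrho(\tau):=i\zeta\cdot\E\fint(u-\bar u-\tilde u)\theta_\tau+i\zeta\cdot\int_0^\tau\E\fint(K_{\tau'}-\bar K_{\tau'})\nabla_\zeta\theta_{\tau-\tau'}\,d\tau' .
\]
In the first term we integrate by parts and use $|\nabla\theta|\le|\nabla_\zeta\theta|+|\zeta|$. Lemma \ref{l.kernel}, Fubini's theorem and \eqref{energy} then give
\[
\int_0^T|\varrho|\la|\zeta|\,\ell^{-1/4}\big(\av{\Theta}+T|\zeta|\big)\lesssim\ell^{-1/4}\kappa^{-1/2}\lesssim\ell^{-\delta}.
\]

\smallskip\noindent\textit{Step 2. (The limit of the mean)} We integrate \eqref{volterra} and exchange the order of integration. For $t'\le t$,
\[
m(t'L)=1-\int_0^{t'}m(t''L)\;\zeta_0\cdot\Big(\kappa I+\int_0^{(t'-t'')L}\bar K_\tau\,d\tau\Big)\zeta_0\;dt''+o(1).
\]
By Lemma \ref{l.gk}, the matrix in brackets is bounded and converges to $\mathsf D$ whenever $t'-t''>0$ is fixed. Therefore
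\[
m(t'L)=1-\zeta_0\cdot\mathsf D\zeta_0\int_0^{t'}m(t''L)\,dt''+o(1),
\]
uniformly in $t'\le t$. Gronwall's lemma gives $m(T)\to e^{-t\zeta_0\cdot\mathsf D\zeta_0}$.

\smallskip\noindent\textit{Step 3. (Self-averaging)} The operators $Q^z_\tau$ are contractions of $L^1$, so \eqref{duhamel} gives $|D_z\fint\theta_T|\le\fint|D_zu|\,\Theta$. On $\cG$, by \eqref{quenched} and the Cauchy--Schwarz inequality,
\[
\Big(\int|D_zu|\,\Theta\Big)^2\la\ell^{-2}\int\omega(x-z)\|\Theta\|^2_{L^2(B_\ell(x))}\,dx .
\]
The integral of the right side in $z$ is $\la\ell^4\int\Theta^2$. By \eqref{cov} and \eqref{energy},
\[
\operatorname{Var}\fint\theta_T\la n\ell^4L^{-3}\,T/\kappa\lesssim\ell^2L^{-2}\kappa^{-1},
\]
which is a negative power of $\ell$. This proves \eqref{char}.
\end{proof}

\subsection{Proof of Lemma \ref{l.kernel}}
We first show that the tracer advances steadily, although the velocity vanishes on the grains. Given a path $X^*$, let $Y^*_\tau:=X^*_\tau-X^*_0+\tau e$. We call the path \emph{regular} if, for all $0\le\tau\le\tau'\le T$,
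\begin{equation}\label{regular}
|Y^*_\tau|\le\Upsilon_\tau:=\ell^{-1/4}(\ell+\tau),\qquad|Y^*_{\tau'}-Y^*_\tau|\le\ell^{-\delta/2}\max(\tau'-\tau,\ell^{1/2}).
\end{equation}

\begin{lem}\label{l.ballistic}
In a good configuration, the diffusion with drift $-u$ and uniform initial law is regular with probability at least $1-\ell^{-A}$.
\end{lem}

\begin{proof}
Let $\psi:=(\Delta-\ell^{-1})^{-1}(u-e)$. The kernel of this operator is the periodization of $-e^{-|x|/\sqrt\ell}/(4\pi|x|)$. By \eqref{quenched}, the $L^6$ norm of $u-e$ on $B_1(x)$ is
\[
\la\ell^{-1/2}+\sum_{z\in\eta}(1+|x-z|)^{-1}\mathbf 1_{|x-z|\le\ell^{1/2}}.
\]
With (G1) and H\"older's inequality on unit balls, this gives $\|\psi\|_\infty\la\ell^{1/2}$ and $\|\nabla\psi\|_\infty\la1$. Moreover,
\[
Y^*_{\tau'}-Y^*_\tau=\int_\tau^{\tau'}(\ell^{-1}\psi-\Delta\psi)(X^*)+\sqrt{2\kappa}\,(W_{\tau'}-W_\tau).
\]
We use the forward--backward decomposition of Lyons and Zheng \cite{LZ}. Apply It\^o's formula to $\psi$ along $X^*$ and along its time reversal on $[0,T]$, and add the results. The drift terms cancel. Thus $2\kappa\int_\tau^{\tau'}\Delta\psi(X^*)$ is a sum of increments of two continuous martingales, whose brackets grow at rate at most $2\kappa\|\nabla\psi\|_\infty^2$.

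We apply the exponential martingale inequality on all intervals with integer endpoints. Outside an event of probability $\lesssim L^2e^{-c(\log\ell)^2}$, we obtain for all $\tau\le\tau'\le T$
\[
|Y^*_{\tau'}-Y^*_\tau|\la\ell^{-1/2}(\tau'-\tau)+\kappa^{-1/2}(1+\tau'-\tau)^{1/2}.
\]
Since $\kappa^{-1/2}\lesssim\ell^{1/4-\delta}$, this implies \eqref{regular}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.kernel}]
\textit{Step 1. (The smoothing error)} We have $u-\bar u-\tilde u=(1-S_{\ell^{1/2}})\xi+(1-S_{\ell^{3/4}})\unl$, which has zero spatial mean. The multiplier of $1-S_s$ is $\lesssim\min(1,s^2|k|^2)$. The normalized Fourier coefficients of $\xi$ have variance $\lesssim nL^{-3}|k|^{-4}$. With \eqref{annealed},
\[
\av{\nabla\Delta^{-1}(u-\bar u-\tilde u)}^2\lesssim nL^{-3}\sum_{k\ne0}\frac{\min(1,\ell^2|k|^4)}{|k|^6}+\ell^{3/2}\av{\unl}^2\la\ell^{-1/2}.
\]

\smallskip\noindent\textit{Step 2. (Integrals along regular paths)} If $\tau'-\tau\ge\ell^{1/2}$, then \eqref{regular} gives $|X^*_{\tau'}-X^*_\tau|\gtrsim\tau'-\tau$ in $\T$. Hence the set of times at which a regular path visits a ball of radius $r\ge\ell^{1/2}$ has diameter $\lesssim r$. Since $|\tilde g_0(x)|\lesssim(\ell^{1/2}+|x|)^{-1}$, a dyadic decomposition gives
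\begin{equation}\label{path1}
\int_0^T|\tilde g_0(X^*_\tau)|\,d\tau\la1 .
\end{equation}
The same holds for the straight path $y-\tau e$.

Next let $s=\ell^{3/4}$ and $f=\cR b_0$, so that $\|f\|_{L^2(B_\ell(x))}\le(\cR\cE_0)\,\omega(x)$. Cut $[0,T]$ into intervals $J_i$ of length at most $\ell$, starting at the times $i\ell$. During $J_i$ the path stays within $2\ell$ of $x_i:=X^*_{i\ell}$. By Jensen's inequality,
\[
\int_{J_i}|S_sf(X^*_\tau)|^2d\tau\lesssim s^{-3}\int_{B_{3\ell}(x_i)}|f(x)|^2\int_{J_i}\mathbf 1_{|X^*_\tau-x|\le s}\,d\tau\,dx\lesssim s^{-2}(\cR\cE_0)^2\omega(x_i)^2 .
\]
The ball $B_{2^k\ell}$ contains $\lesssim2^k$ of the points $x_i$, so $\sum_i\omega(x_i)\lesssim1$. Therefore
\begin{equation}\label{path2}
\int_0^T|S_s\cR b_0(X^*_\tau)|\,d\tau\lesssim\ell^{1/2}s^{-1}\cR\cE_0=\ell^{-1/4}\cR\cE_0 .
\end{equation}

\smallskip\noindent\textit{Step 3. (Reduction to one grain)} We have $\bar K_\tau=\int\tilde g_z(y-\tau e)\otimes g_z(y)\,\nu(dz)$ for every $y$. By Minkowski's inequality and stationarity, it suffices to show, uniformly in the mark of a grain placed at the origin, that
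\begin{equation}\label{goal}
n\int_\T\Big\|\int_0^T\big|h_{0,\tau}(y)\otimes D_0u(y)-\tilde g_0(y-\tau e)\otimes g_0(y)\big|\,d\tau\Big\|_{L^2(\P)}dy\la\ell^{-1/4}.
\end{equation}
We may restrict to $\cG$ and to regular paths. Indeed, let $p(y)$ be the probability of an irregular path from $y$ in the configuration $\eta+\delta_0$. On $\cG$ we have $\fint p^3\le\ell^{-A}$ by Lemma \ref{l.ballistic}. Also $\|h_0\|_\infty+\|D_0u\|_{L^6}\lesssim L^C$ always. By H\"older's inequality, the discarded part is $\lesssim L^{C'}\ell^{-A/3}$.

The Cauchy--Schwarz inequality on balls of radius $\ell$ and Lemma \ref{l.flow} give, for any random variable $Z$,
\begin{equation}\label{L1}
n\int\|\mathbf 1_\cG Z\,D_0u(y)\|_{L^2(\P)}dy\la\|Z\|_{L^2(\P)},\qquad n\int\|b_0(y)\|_{L^2(\P)}dy\la\ell^{-1/2}.
\end{equation}

\smallskip\noindent\textit{Step 4. (Proof of \eqref{goal})} For a regular path from $y$, the phase $\vartheta_\tau:=\zeta\cdot(y-X^*_\tau-\tau\bar u)$ satisfies $|\vartheta_\tau|\lesssim\Upsilon_\tau/\ell$, because $|\bar u-e|\la\ell^{-1/2}$. The matrix in \eqref{goal} is the expectation over paths of
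\[
e^{i\vartheta_\tau}S_{\ell^{3/4}}\cR b_0(X^*_\tau)\otimes D_0u(y)\;+\;e^{i\vartheta_\tau}\tilde g_0(X^*_\tau)\otimes b_0(y)\;+\;\big(e^{i\vartheta_\tau}\tilde g_0(X^*_\tau)-\tilde g_0(y-\tau e)\big)\otimes g_0(y).
\]
The first term contributes $\la\ell^{-1/4}$, by \eqref{path2}, \eqref{L1} and $\|\cR\cE_0\|_{L^2(\P)}\la1$. The second contributes $\la\ell^{-1/2}$, by \eqref{path1} and \eqref{L1}.

For the third term, let $\Sigma:=\bigcup_{\tau\le T}B_{2\Upsilon_\tau}(\tau e)$. The part of this union with $\tau\le\ell$ lies in a cylinder of radius $4\ell^{3/4}$ and length $\lesssim\ell$. The part with $\tau\simeq2^k\ell$ has volume $\lesssim\ell^{-1/2}\tau^3$, and $w\lesssim\ell^2\tau^{-3}$ there. Hence $n\int_\Sigma w\la\ell^{-1/2}$. By \eqref{path1}, the points $y\in\Sigma$ contribute $\la\ell^{-1/2}$.

If $y\notin\Sigma$, then $|Y^*_\tau|\le\frac12|y-\tau e|$ for all $\tau\le T$. The mean value theorem gives
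\[
\big|e^{i\vartheta_\tau}\tilde g_0(X^*_\tau)-\tilde g_0(y-\tau e)\big|\lesssim\Upsilon_\tau\,(w_1+\ell^{-1}w)(y-\tau e).
\]
By \eqref{conv}, these points contribute
\[
\lesssim n\int_0^T\Upsilon_\tau\,\big(w*w_1+\ell^{-1}w*w\big)(\tau e)\,d\tau\la\ell^{-2}\int_0^\infty\frac{\ell^{-1/4}(\ell+\tau)}{(1+\tau/\ell)^3}\,d\tau=\ell^{-1/4}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}, (c)}\label{s.c}

We use the objects of Section \ref{s.b} with $\zeta=0$ and $T=L/2$. Fix a unit vector $q$. Let $\chi$ be the periodic corrector, defined by
\[
-(\kappa\Delta+u\cdot\nabla)\chi=q\cdot\Big(u-\fint u\Big),\qquad\fint\chi=0 .
\]
The process $q\cdot(X_\tau-\tau\fint u)+\chi(X_\tau)$ is a martingale. Therefore $\mathsf D_\eps$ exists and $\eps^{-\alpha}q\cdot\mathsf D_\eps q=\kappa\fint|q+\nabla\chi|^2$. Testing the equation with $\chi$, we get
\[
\eps^{-\alpha}q\cdot\E[\mathsf D_\eps]q=\kappa+\mathcal X,\qquad\mathcal X:=\kappa\av{\nabla\chi}^2=q\cdot\E\fint(u-\bar u)\chi<\infty .
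\]
As $\mathsf D_\eps$ is symmetric, it remains to show that $\mathcal X\to a_L(q\cdot e)^2$.

Let $f_z:=D_zu\cdot(q+\nabla\chi)$, and note that $\fint f_z=q\cdot\fint D_zu$. Subtracting the equations for $\chi^z$ and $\chi$ gives
\[
D_z\chi=\int_0^\infty Q^z_\tau\Big(f_z-\fint f_z\Big)d\tau .
\]
By \eqref{cov} and time reversal,
\[
\E\fint\tilde u\,\chi=\E\fint\Big(\int_0^TK_\tau\,d\tau+K^\infty\Big)(q+\nabla\chi),
\]
where
\[
K^\infty:=\int h^\infty_z\otimes D_zu\,\nu(dz),\qquad h^\infty_z:=\int_T^\infty\Big(h_{z,\tau}-\fint h_z\Big)d\tau-T\fint h_z .
\]
Nash's inequality for functions of mean zero holds on $\T$ with a constant independent of $L$. Since the drift is divergence-free, Nash's argument \cite{Nash} gives
\[
\Big\|h_{z,\tau}-\fint h_z\Big\|_\infty\lesssim(\kappa\tau)^{-3/2}\|h_z\|_{L^1}.
\]
Moreover $\|h_z\|_{L^1}\la\ell^2(1+\cR\cE_z)$. By Minkowski's inequality, stationarity and \eqref{L1},
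\[
\av{K^\infty}\la\ell^2\big(\kappa^{-3/2}L^{-1/2}+L^{-2}\big)\lesssim\ell^{-1/4},
\]
where we used $L\gtrsim\ell^6$ and $\kappa\gtrsim\ell^{-1/2}$.

We combine this with Lemma \ref{l.kernel} and with $\fint\nabla\chi=0$. The result is
\[
\Big|\mathcal X-q\cdot\int_0^T\bar K_\tau\,d\tau\;q\Big|\la\ell^{-1/4}\big(1+\av{\nabla\chi}\big)\lesssim\ell^{-1/4}+\ell^{-\delta}\sqrt{\mathcal X}.
\]
By Lemma \ref{l.gk}, it follows first that $\mathcal X$ is bounded, and then that $\mathcal X\to a_L(q\cdot e)^2$.\qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{l.gk}]
By \eqref{conv}, for $\ell\tau\le T$ we have $\ell\,|C_s(\ell\tau e')|\lesssim(1+\tau)^{-3}\log(2+\tau)$. This proves the first claim and allows us to use dominated convergence. The Fourier series of $\ell\,C_s(\ell x)$ is a Riemann sum with mesh $2\pi\ell/L\to0$. Since $36\pi^2n\ell^2=6\pi/\E[\rho]$, it converges, locally uniformly in $x$, to
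\[
\mathcal C(x):=6\pi\,\frac{\E[\rho^2]}{\E[\rho]}\int_{\R^3}e^{ik\cdot x}\,\frac{\Pi_ke\otimes\Pi_ke}{(1+|k|^2)^2}\,\frac{dk}{(2\pi)^3}.
\]
The function $\mathcal C$ is even, and $\Pi_ke=e$ for $k\in e^\perp$. By Fourier inversion in the direction $e$,
\[
\int_0^\infty\mathcal C(\tau e)\,d\tau=3\pi\,\frac{\E[\rho^2]}{\E[\rho]}\int_{e^\perp}\frac{e\otimes e}{(1+|k|^2)^2}\,\frac{dk}{(2\pi)^2}=\frac34\,\frac{\E[\rho^2]}{\E[\rho]}\;e\otimes e .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.good}]
It suffices to consider dyadic radii and centres on a grid, so the union bounds below cost only a power of $\ell$. A ball of radius $2\ell^{1/2}$ contains more than $M$ centres with probability at most $(C\ell^{-1/2})^{M+1}$. This gives (G1).

For (G2), enclose $B_r(x)$ in a cube $Q$ of side $8r$. For $k\in\Z^3$, let $Z_k$ be the sum $\sum_{z\in\eta\cap Q}\rho_ze^{2\pi ik\cdot z/(8r)}$ minus its mean. Since $nr^3\gtrsim1$, Bernstein's inequality gives $\|Z_k\|_{L^p(\P)}\lesssim p\sqrt{nr^3}$ for $p\ge2$. The same bound holds for $Z:=(\sum_k(1+|k|)^{-4}|Z_k|^2)^{1/2}$. Expanding $\varphi$ in a Fourier series on $Q$, we bound the left side of (G2) by $CZr^{1/2}\|\nabla^2\varphi\|_{L^2}$. We conclude by Markov's inequality, with $p$ a large multiple of $\log\ell$.

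For (G3), tile $\T$ by cubes with side between $\ell^{1/2}$ and $2\ell^{1/2}$. Select a cube if it contains, together with its neighbours, at least two centres. Every crowded centre lies in a selected cube. Each cube is selected with probability $\lesssim\ell^{-1}$, and these events split into boundedly many independent families. The mean number of selected cubes that meet $B_r(x)$ is $\lesssim r^3\ell^{-5/2}\le r\ell^{-1/2}$. By Chernoff's bound, this number is $\lesssim r\ell^{-1/2}$ outside an event of probability $\lesssim\exp(-\ell^{1/6})$. By (G1) each cube contains boundedly many centres, and (G3) follows after increasing $M$.

Finally, one new point creates at most $M+1$ crowded centres. It changes the left side of (G2) by $O(\|\varphi\|_\infty)$, and $\|\varphi\|_\infty\lesssim r^{1/2}\|\nabla^2\varphi\|_{L^2}$.
\end{proof}

\begin{proof}[Proof of the claim in Remark \ref{rem}, (ii)]
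Let $f:=\sum_{z\in\eta}f_0(\cdot-z)$, where $f_0\ge0$ is a fixed smooth bump function equal to $1$ on $B_{\rho_+}$. By \eqref{quenched},
\[
\E\fint\big(f+|\nabla f|^2+|\Delta f|+|u||\nabla f|\big)\la n .
\]
It\^o's formula, stationarity and Doob's inequality give $\E\mathbf E\sup_{\tau\le T}f(X_\tau)\la nT+\sqrt{nT}$. In case (a), $nT$ is bounded by a negative power of $\ell$. Since $f\ge1$ on the grains, the claim follows from Markov's inequality.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{All} G. Allaire, Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes II, \emph{Arch. Ration. Mech. Anal.} 113 (1991).
\bibitem{Bear} J. Bear, \emph{Dynamics of Fluids in Porous Media}, Elsevier, 1972.
\bibitem{BGW} R. N. Bhattacharya, V. K. Gupta, H. F. Walker, Asymptotics of solute dispersion in periodic porous media, \emph{SIAM J. Appl. Math.} 49 (1989).
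\bibitem{Bre} H. Brenner, Dispersion resulting from flow through spatially periodic porous media, \emph{Phil. Trans. R. Soc. A} 297 (1980).
\bibitem{CDL} G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna--Lions flow, \emph{J. Reine Angew. Math.} 616 (2008).
\bibitem{DP} M. W. Deem, J.-M. Park, Dispersion coefficients by a field-theoretic renormalization of fluid mechanics, arXiv:cond-mat/0109180.
\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).
\bibitem{FK} A. Fannjiang, T. Komorowski, Limit theorems for motions in a flow with a nonzero drift, arXiv:math/9907159.
\bibitem{Gal} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.
\bibitem{Giu} A. Giunti, Derivation of Darcy's law in randomly perforated domains, \emph{Calc. Var. Partial Differential Equations} 60 (2021); arXiv:2101.01046.
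\bibitem{GH} A. Giunti, R. M. H\"ofer, Homogenisation for the Stokes equations in randomly perforated domains under almost minimal assumptions on the size of the holes, \emph{Ann. Inst. H. Poincar\'e C} 36 (2019).
\bibitem{GO} A. Gloria, F. Otto, An optimal variance estimate in stochastic homogenization of discrete elliptic equations, \emph{Ann. Probab.} 39 (2011).
\bibitem{Hin} E. J. Hinch, An averaged-equation approach to particle interactions in a fluid suspension, \emph{J. Fluid Mech.} 83 (1977).
\bibitem{HH} R. M. H\"ofer, E. H\"ubner-Rosenau, Homogenization of the Navier--Stokes equations in a randomly perforated domain in the inviscid limit, arXiv:2604.14792.
\bibitem{HJ} R. M. H\"ofer, J. Jansen, Convergence rates and fluctuations for the Stokes--Brinkman equations as homogenization limit in perforated domains, \emph{Arch. Ration. Mech. Anal.} 248 (2024); arXiv:2004.04111.
\bibitem{KP} H. Kesten, G. C. Papanicolaou, A limit theorem for turbulent diffusion, \emph{Comm. Math. Phys.} 65 (1979).
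\bibitem{KB} D. L. Koch, J. F. Brady, Dispersion in fixed beds, \emph{J. Fluid Mech.} 154 (1985).
\bibitem{KCBB} D. L. Koch, R. G. Cox, H. Brenner, J. F. Brady, The effect of order on dispersion in porous media, \emph{J. Fluid Mech.} 200 (1989).
\bibitem{KR} N. V. Krylov, M. R\"ockner, Strong solutions of stochastic equations with singular time dependent drift, \emph{Probab. Theory Related Fields} 131 (2005).
\bibitem{LP} G. Last, M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.
\bibitem{LZ} T. J. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988).
\bibitem{Nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80 (1958).
\bibitem{Nov} E. A. Novikov, Functionals and the random-force method in turbulence theory, \emph{Sov. Phys. JETP} 20 (1965).
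\bibitem{Rub} J. Rubinstein, On the macroscopic description of slow viscous flow past a random array of spheres, \emph{J. Stat. Phys.} 44 (1986).
\bibitem{Saf} P. G. Saffman, A theory of dispersion in a porous medium, \emph{J. Fluid Mech.} 6 (1959).
\end{thebibliography}

\end{document}
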